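\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=16cm,textheight=22cm,centering]{geometry}
\usepackage{mathtools}
\usepackage{amssymb,amsfonts}
\usepackage{amsthm}
\usepackage{indentfirst}
\usepackage{cite}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=red,citecolor=blue,urlcolor=black}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title{The Grid Ramsey Problem via Tree Palette Constructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The grid Ramsey number $G(r)$ is the minimum $n$ such that every $r$-coloring of the edges of $K_n\,\square\,K_n$ contains a rectangle in which opposite edges have the same color. It is the two-dimensional case of Shelah's cube lemma. Shelah proved that $G(r)\le r^{\binom{r+1}{2}}+1$, while the best known lower bound, due to Conlon, Fox, Lee and Sudakov, is quasi-polynomial.

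In this paper, we prove that $G(r)>2^{\sqrt r/6-1}$. Hence $G(r)=2^{r^{\Theta(1)}}$, which settles the type of growth in a problem raised by Graham, Rothschild and Spencer. The proof uses a palette whose supports are random subtrees of a binary tree. The way in which the supports intersect excludes the forbidden rectangles, and an exponential moment estimate bounds the number of colors.

As a first application, we show that the hypergraph Erd\H{o}s--Gy\'arf\'as function satisfies $f_k(n,k+1,k)=(\log n)^{\Theta_k(1)}$ for every $k\ge3$. The previous upper bound was $\exp((\log n)^{2/5+o(1)})$. As a second application, we show that the local rainbow number of the path with three edges is $(\log n)^{\Theta(1)}$, which answers a question of Alon and Ben-Eliezer up to the value of the exponent.
\end{abstract}

\section{Introduction}\label{sec:intro}
The \emph{grid graph} $\Gamma_n=K_n\,\square\,K_n$ has vertex set $[n]\times[n]$, and two vertices are adjacent if they agree in exactly one coordinate. An edge $\{(x,y),(x',y)\}$ is \emph{horizontal}, and an edge $\{(x,y),(x,y')\}$ is \emph{vertical}. For $x\ne x'$ and $y\ne y'$, the set $\{x,x'\}\times\{y,y'\}$ spans a \emph{rectangle}. In an edge-coloring of $\Gamma_n$, a rectangle is \emph{alternating} if its two horizontal edges have the same color and its two vertical edges have the same color. The \emph{grid Ramsey number} $G(r)$ is the minimum $n$ such that every $r$-coloring of $E(\Gamma_n)$ has an alternating rectangle. Dually, $g(n)$ is the minimum number of colors in a coloring of $E(\Gamma_n)$ with no alternating rectangle.

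The finiteness of $G(r)$ is the first nontrivial case of the cube lemma, on which Shelah~\cite{Sh} based his primitive recursive bound for the Hales--Jewett theorem. Two applications of the pigeonhole principle give
\begin{equation}\label{eq:shelah}
 G(r)\le r^{\binom{r+1}{2}}+1.
\end{equation}
Gy\'arf\'as~\cite{Gy}, Corsten~\cite{Co} and Mili\'cevi\'c~\cite{Mi} improved the lower-order terms in~\eqref{eq:shelah}. Graham, Rothschild and Spencer~\cite{GRS} asked whether~\eqref{eq:shelah} can be replaced by a polynomial in $r$. Early constructions were given by Heinrich~\cite{He} and by Faudree, Gy\'arf\'as and Sz\H{o}nyi~\cite{FGS}, and they reached $G(r)=\Omega(r^3)$. Conlon, Fox, Lee and Sudakov~\cite[Theorem~1.2]{CFLS} showed that the answer is negative by proving
\begin{equation}\label{eq:cfls}
 G(r)>2^{c(\log r)^{5/2}/\sqrt{\log\log r}}.
\end{equation}
To our knowledge, this is the best published lower bound. Estimates~\eqref{eq:shelah} and~\eqref{eq:cfls} are an exponential apart, and so the basic question about the growth of $G(r)$ has remained open.

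\begin{problem}\label{prob:grid}
Is $G(r)$ at most quasi-polynomial in $r$, or is it exponential in a power of $r$?
\end{problem}

In this paper, we solve Problem~\ref{prob:grid} by showing that the second alternative holds.

\begin{theorem}\label{thm:grid}
For every $r\ge1$, we have
\[
 G(r)>2^{\sqrt r/6-1},
\]
which, together with~\eqref{eq:shelah}, yields $G(r)=2^{r^{\Theta(1)}}$.
\end{theorem}

The grid Ramsey problem is closely tied to the generalized Ramsey numbers of Erd\H{o}s and Shelah, which were studied systematically by Erd\H{o}s and Gy\'arf\'as~\cite{EG}. Let $f_k(n,p,q)$ be the minimum number of colors in a coloring of the $k$-subsets of $[n]$ in which every $p$-set receives at least $q$ colors. For $p=k+1$, the value $q=k+1$ requires at least $n-k+1$ colors, since the $k$-sets containing a fixed $(k-1)$-set must all have different colors. For the next value $q=k$, the known upper bound is
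\begin{equation}\label{eq:JJ}
 f_k(n,k+1,k)\le\exp\bigl((\log n)^{2/5+o(1)}\bigr)\qquad(k\ge3).
\end{equation}
This was proved for $k=3$ in~\cite{CFLS} and for all $k\ge3$ by Janzer and Janzer~\cite[Theorem~1.16]{JJ}. We show that this function is polylogarithmic.

\begin{theorem}\label{thm:EG}
For every fixed $k\ge3$, we have
\[
 \Omega_k\Bigl(\sqrt{\log n/\log\log n}\Bigr)\le f_k(n,k+1,k)\le O_k\bigl((\log n)^{3k-3}\bigr).
\]
Moreover, $f_3(n,4,3)=O((\log n)^4)$.
\end{theorem}
The lower bound is an easy consequence of~\eqref{eq:shelah}. The new content is the upper bound.

Motivated by a problem of Karchmer and Wigderson in circuit complexity~\cite{Wi}, Alon and Ben-Eliezer~\cite{AB} introduced the following parameter of a graph $H$. Assign to each vertex $v$ of $K_n$ a coloring $c_v$ of $E(K_n)$. Let $\ell(n,H)$ be the minimum number of colors for which this can be done so that every copy of $H$ is rainbow under $c_v$ for some vertex $v$ of the copy. For the path $P_3$ with three edges, they proved that
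\begin{equation}\label{eq:AB}
 \ell(n,P_3)=\Omega\bigl((\log n/\log\log n)^{1/4}\bigr),
\end{equation}
and they asked for better estimates. Janzer and Janzer~\cite{JJ} showed that $\ell(n,P_3)$ obeys the bound in~\eqref{eq:JJ}. We obtain the following.

\begin{corollary}\label{cor:local}
We have $\ell(n,P_3)=O((\log n)^4)$. Together with~\eqref{eq:AB}, this yields $\ell(n,P_3)=(\log n)^{\Theta(1)}$.
\end{corollary}

All three results are deduced from the next theorem.

\begin{theorem}\label{thm:main}
For every $n\ge2$, the edges of $\Gamma_n$ can be colored with at most $36(\log n+1)^2$ colors so that no rectangle is alternating.
\end{theorem}

Our construction resembles the scheme of Bai, Hu, Liu and Wang~\cite{BHLW}, who build on the pair colorings of Conlon, Fox, Gunby, He, Mubayi, Suk and Verstra\"ete~\cite{CFGHMSV}. In that scheme, lower-dimensional objects receive independent labels from a small alphabet. The edges are then colored by means of a palette whose supports overlap so little that a forbidden configuration is excluded deterministically, and probability enters only through a separate counting estimate. In~\cite{BHLW} the supports form a linear hypergraph, so there are only polynomially many of them. Here we need exponentially many, and we take them to be subtrees of a binary tree. A support of the first kind meets a support of the second kind in exactly one branch, while the intersection of two random supports of the same kind is a critical branching process. We use an estimate for this process, whereas~\cite{BHLW} uses a container argument.

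Two ingredients come from Conlon, Fox, Lee and Sudakov~\cite[Section~3]{CFLS}. They color the edges in one direction with random tags, and the edges in the other direction by a proper coloring of the graph on which the tags agree. In their simplest construction the tags are attached to the levels of a fixed binary tree, and agreement on $j$ levels costs $2^j$ colors. In ours, the tags are attached to the nodes of the random supports, and agreement at $j$ nodes costs at most $j+1$ colors. The supports themselves can be viewed as strategies in a two-party protocol tree, a standard notion in communication complexity~\cite{KN}. The passage from triples to $k$-sets in Theorem~\ref{thm:EG} is in the spirit of~\cite{JJ}, and the deduction of Corollary~\ref{cor:local} is taken from that paper.
\medskip

\noindent\textit{Organization}. Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:construction} states the key lemma and defines the coloring, and Section~\ref{sec:exclusion} shows that this coloring has no alternating rectangle. Section~\ref{sec:counting} contains the probabilistic estimates. The main results are derived in Section~\ref{sec:proofs}.

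\section{Terminology and Preliminary Results}\label{sec:prelim}
\subsection{Notation}
We write $[n]=\{1,\ldots,n\}$, and all logarithms have base $2$. The chromatic number of a graph $C$ is $\chi(C)$. A coloring of $E(\Gamma_n)$ is \emph{alternating-free} if it has no alternating rectangle.

Fix a positive integer $m$. A \emph{word} is a binary string $w$ of length $|w|\le2m$, and $\varnothing$ is the empty word. Words of length $2m$ are \emph{leaves}, and shorter words are \emph{nodes}. The \emph{children} of a node $w$ are $w0$ and $w1$, and its \emph{type} is the residue of $|w|$ modulo $2$, viewed as an element of $\{0,1\}$. We write $u\preceq w$ if $u$ is a prefix of $w$, possibly equal to $w$, and in that case we say that $w$ \emph{extends} $u$. The longest common prefix of $w$ and $w'$ is $w\wedge w'$. Every leaf has exactly $m$ proper prefixes of each type.

\subsection{Palettes and labels}
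Let $q$ be a positive integer. A \emph{labeling} assigns to every $v\in[n]$ and every node $w$ a \emph{bit} $b(v,w)\in\{0,1\}$ and a \emph{tag} $t(v,w)\in[q]$. A \emph{random labeling} chooses all bits and tags uniformly and independently.

\begin{definition}\label{def:support}
For $i\in\{0,1\}$ and $v\in[n]$, the \emph{support} $S_i(v)$ is the set of words $w$ with the following property: for every proper prefix $u$ of $w$ that has type $i$, the letter of $w$ that follows $u$ is $b(v,u)$. The \emph{tree palette} of the labeling is the family of all these supports.
\end{definition}
Thus $S_i(v)$ is closed under taking prefixes. A node of $S_i(v)$ of type $i$ has exactly one child in $S_i(v)$, and a node of $S_i(v)$ of type $1-i$ has both children in $S_i(v)$.

\begin{definition}\label{def:list}
For $i\in\{0,1\}$ and distinct $v,v'\in[n]$, the \emph{list} $L_i(v,v')$ consists of the nodes $w\in S_i(v)\cap S_i(v')$ of type $i$ such that $b(v,w)\ne b(v',w)$. The \emph{conflict graph} $C_i(v,v')$ has vertex set $L_i(v,v')$, and two distinct nodes $w,w'$ are adjacent in it if
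\[
 t(v,w\wedge w')=t(v',w\wedge w').
\]
\end{definition}
Both objects depend only on $i$ and the unordered pair $\{v,v'\}$. A node of $L_i(v,v')$ has no child in $S_i(v)\cap S_i(v')$, so no member of the list is a proper prefix of another.

\subsection{Two known estimates}
If $r=g(n)$, then $n<G(r)$. Hence~\eqref{eq:shelah} gives $n\le r^{\binom{r+1}{2}}$, and so
\begin{equation}\label{eq:g-lower}
 g(n)=\Omega\Bigl(\sqrt{\log n/\log\log n}\Bigr).
\end{equation}
The following inequality is used only to obtain the exponent $4$ in Theorem~\ref{thm:EG} and Corollary~\ref{cor:local}.

\begin{lemma}[Conlon, Fox, Lee and Sudakov {\cite[Section~1.2]{CFLS}}]\label{lem:cfls}
For every $n\ge2$, we have $f_3(2n,4,3)\le2\lceil\log n\rceil^2g(n)$.
\end{lemma}

\section{The Construction}\label{sec:construction}
For $x,y\in[n]$, define a leaf $P(x,y)$ one letter at a time. Start from $\varnothing$. If the current node $w$ has type $0$, append $b(x,w)$. If it has type $1$, append $b(y,w)$. By Definition~\ref{def:support}, the intersection $S_0(x)\cap S_1(y)$ is exactly the set of prefixes of $P(x,y)$. A labeling is \emph{separating} if $P$ takes different values at the two ends of every edge of $\Gamma_n$.

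Theorem~\ref{thm:main} rests on the next lemma, which is proved in Section~\ref{sec:proofs}.

\begin{lemma}\label{lem:key}
Let $n\ge2$, and put $m=\lceil3\log n\rceil+2$ and $q=4m$. There is a separating labeling such that $\chi(C_i(v,v'))\le m$ for every $i\in\{0,1\}$ and all distinct $v,v'\in[n]$.
\end{lemma}

\subsection{Common supports and split nodes}
Fix a separating labeling. The \emph{split node} of an edge of $\Gamma_n$ is the longest common prefix of the two leaves assigned to its ends. It is a node, because these leaves are distinct. The next lemma confines the split node of a horizontal edge to a list that does not depend on the second coordinate, and similarly for vertical edges.

\begin{lemma}\label{lem:split}
The split node of $\{(x,y),(x',y)\}$ belongs to $L_0(x,x')$. The split node of $\{(x,y),(x,y')\}$ belongs to $L_1(y,y')$.
\end{lemma}
\begin{proof}
Let $w=P(x,y)\wedge P(x',y)$. Since $w$ is a prefix of both leaves, it lies in $S_0(x)\cap S_0(x')$. The two leaves continue from $w$ with different letters. If $w$ had type $1$, both letters would be $b(y,w)$. Hence $w$ has type $0$, and the two letters are $b(x,w)$ and $b(x',w)$. Therefore $w\in L_0(x,x')$. The second assertion follows in the same way, with the two types and the two coordinates interchanged.
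\end{proof}

\subsection{The coloring}
Suppose that every conflict graph has chromatic number at most $s$. For each $i\in\{0,1\}$ and each unordered pair $\{v,v'\}$, fix a proper coloring
\[
 \psi_i^{v,v'}:L_i(v,v')\to[s]
\]
of $C_i(v,v')$. For an edge $e$ of $\Gamma_n$ with split node $w$, put
\begin{equation}\label{eq:coloring}
 \varphi(e)=
 \begin{cases}
 \bigl(t(y,w),\ \psi_0^{x,x'}(w)\bigr),&\text{if }e=\{(x,y),(x',y)\},\\[1mm]
 \bigl(t(x,w),\ \psi_1^{y,y'}(w)\bigr),&\text{if }e=\{(x,y),(x,y')\}.
 \end{cases}
\end{equation}
By Lemma~\ref{lem:split}, this defines a coloring $\varphi:E(\Gamma_n)\to[q]\times[s]$.

\section{Excluding Forbidden Configurations}\label{sec:exclusion}
No randomness is used in this section. The argument examines the node at which the four leaves of a rectangle first diverge.

\begin{proposition}\label{prop:exclusion}
If a labeling is separating and all its conflict graphs have chromatic number at most $s$, then the coloring~\eqref{eq:coloring} is alternating-free. In particular, $g(n)\le qs$.
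\end{proposition}
\begin{proof}
Fix a rectangle $\{x,x'\}\times\{y,y'\}$, and let $u$ be the longest common prefix of
\[
 P(x,y),\qquad P(x',y),\qquad P(x,y'),\qquad P(x',y').
\]
These leaves are not all equal. Hence $u$ is a node, and the four letters that follow $u$ are not all equal.

Suppose that $u$ has type $1$, and write $a=b(y,u)$ and $a'=b(y',u)$. Then
\begin{equation}\label{eq:branches}
 ua\preceq P(x,y)\wedge P(x',y)\qquad\text{and}\qquad ua'\preceq P(x,y')\wedge P(x',y').
\end{equation}
In particular $a\ne a'$, and so both vertical edges of the rectangle have split node $u$. The first coordinates of their colors are $t(x,u)$ and $t(x',u)$. If these tags differ, the rectangle is not alternating.

We may therefore assume that $t(x,u)=t(x',u)$. Let $w$ and $w'$ be the split nodes of the horizontal edges $\{(x,y),(x',y)\}$ and $\{(x,y'),(x',y')\}$, respectively. By Lemma~\ref{lem:split}, both belong to $L_0(x,x')$. By~\eqref{eq:branches}, they extend different children of $u$. Thus $w\ne w'$ and $w\wedge w'=u$, which makes $w$ and $w'$ adjacent in $C_0(x,x')$. It follows that $\psi_0^{x,x'}(w)\ne\psi_0^{x,x'}(w')$, so the horizontal edges have different colors.

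If $u$ has type $0$, the same argument applies with the coordinates interchanged. Both horizontal edges then have split node $u$. Either $t(y,u)\ne t(y',u)$ and these edges have different colors, or the split nodes of the vertical edges are adjacent in $C_1(y,y')$ and the vertical edges have different colors.
\end{proof}

\section{Counting Conflicts}\label{sec:counting}
Throughout this section, $m\ge2$, $q=4m$, and the labeling is random.

\subsection{Separation}
\begin{lemma}\label{lem:separating}
The probability that the labeling is not separating is at most $n^32^{-m}$.
\end{lemma}
\begin{proof}
Consider a horizontal edge $\{(x,y),(x',y)\}$. The leaf $P(x,y)$ is determined by the bits of $x$ at nodes of type $0$ and the bits of $y$ at nodes of type $1$. Condition on these bits. The bits of $x'$ at nodes of type $0$ remain independent and uniform, even when $x'=y$. If $P(x',y)=P(x,y)$, then $b(x',u)=b(x,u)$ for each of the $m$ proper prefixes $u$ of $P(x,y)$ that have type $0$. This has probability $2^{-m}$. The same bound holds for a vertical edge, using the $m$ proper prefixes of type $1$. Since $\Gamma_n$ has $2n\binom n2\le n^3$ edges, the lemma follows from the union bound.
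\end{proof}

\subsection{The chromatic number of a conflict graph}
\begin{lemma}\label{lem:chromatic}
For every $i\in\{0,1\}$ and all distinct $v,v'\in[n]$,
\[
 \mathbb P\bigl(\chi(C_i(v,v'))>m\bigr)\le4\cdot2^{-m}.
\]
\end{lemma}
\begin{proof}
Write $S=S_i(v)\cap S_i(v')$, $L=L_i(v,v')$ and $C=C_i(v,v')$. We define a nonnegative integer $Y(w)$ for every word $w$, working from the leaves toward the root. For a leaf $w$, let $Y(w)=0$. For a node $w$ of type $i$, let
\begin{equation}\label{eq:Y-own}
 Y(w)=
 \begin{cases}
 0,&\text{if }b(v,w)\ne b(v',w),\\
 Y(wa),&\text{if }b(v,w)=b(v',w)=a.
 \end{cases}
\end{equation}
For a node $w$ of type $1-i$, let
\begin{equation}\label{eq:Y-other}
 Y(w)=
 \begin{cases}
 Y(w0)+Y(w1)+1,&\text{if }t(v,w)=t(v',w),\\
 \max\{Y(w0),Y(w1)\},&\text{if }t(v,w)\ne t(v',w).
 \end{cases}
\end{equation}

\medskip\noindent\textbf{Coloring from the leaves.}
Let $C[w]$ be the subgraph of $C$ induced by the members of $L$ that extend $w$.

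\begin{claim}\label{cl:recursion}
For every $w\in S$, we have $\chi(C[w])\le Y(w)+1$.
\end{claim}
\begin{proof}
We use downward induction on $|w|$. If $w$ is a leaf, then $C[w]$ has no vertices.

Let $w$ be a node of type $i$. If $b(v,w)\ne b(v',w)$, then no child of $w$ lies in $S$, and $w$ is the only vertex of $C[w]$. If both bits equal $a$, then $w\notin L$ and $wa$ is the only child of $w$ in $S$. Hence $C[w]=C[wa]$, and the induction hypothesis applies.

Let $w$ be a node of type $1-i$. Then $w\notin L$, and both children of $w$ lie in $S$. The vertex set of $C[w]$ is the disjoint union of those of $C[w0]$ and $C[w1]$. A vertex of $C[w0]$ and a vertex of $C[w1]$ have longest common prefix $w$. If $t(v,w)\ne t(v',w)$, there is therefore no edge between the two parts, and $\max\{Y(w0),Y(w1)\}+1$ colors suffice. Otherwise, we color the two parts with disjoint sets of colors, using at most $(Y(w0)+1)+(Y(w1)+1)=Y(w)+1$ colors.
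\end{proof}

\medskip\noindent\textbf{The exponential moment.}
The variable $Y(w)$ is a function of the labels of $v$ and $v'$ at the nodes extending $w$. Consequently, for every node $w$, the variables $Y(w0)$, $Y(w1)$ and the labels at $w$ are mutually independent. The distribution of $Y(w)$ depends only on $|w|$, so we may set
\[
 \varepsilon_j=\mathbb E\,2^{Y(w)}-1\qquad(|w|=j,\ 0\le j\le2m).
\]
Note that $\varepsilon_{2m}=0$ and that every $\varepsilon_j$ is nonnegative.

Let $j<2m$. If $j\equiv i\pmod2$, then the two bits in~\eqref{eq:Y-own} agree with probability $1/2$, and hence
\begin{equation}\label{eq:eps-own}
 \varepsilon_j=\varepsilon_{j+1}/2.
\end{equation}
Suppose that $j\not\equiv i\pmod2$. The two tags in~\eqref{eq:Y-other} agree with probability $1/q$, and conditional on this event the expectation of $2^{Y(w)}$ is $2(1+\varepsilon_{j+1})^2$. For nonnegative $A$ and $B$, we have $2^{\max\{A,B\}}\le2^A+2^B-1$. Thus, conditional on the tags being different, the expectation is at most $1+2\varepsilon_{j+1}$. It follows that
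\begin{equation}\label{eq:eps-other}
 \varepsilon_j\le2\varepsilon_{j+1}+\frac2q(1+\varepsilon_{j+1})^2.
\end{equation}
The factor $1/2$ in~\eqref{eq:eps-own} cancels the factor $2$ in~\eqref{eq:eps-other}. More precisely, for $j\equiv i\pmod2$ with $j\le2m-2$, we obtain
\begin{equation}\label{eq:eps-two}
 \varepsilon_j\le\varepsilon_{j+2}+\frac{(1+\varepsilon_{j+2})^2}{q}.
\end{equation}

\begin{claim}\label{cl:moment}
We have $\mathbb E\,2^{Y(\varnothing)}\le4$.
\end{claim}
\begin{proof}
We first show, by downward induction, that
\begin{equation}\label{eq:eps-bound}
 \varepsilon_j\le\frac{2m-j}{2m}\qquad(0\le j\le2m,\ j\equiv i\!\!\pmod2).
\end{equation}
The largest such $j$ is $2m$ or $2m-1$. In both cases $\varepsilon_j=0$, using~\eqref{eq:eps-own} in the second. If~\eqref{eq:eps-bound} holds for $j+2$, then $\varepsilon_{j+2}\le1$, and~\eqref{eq:eps-two} gives
\[
 \varepsilon_j\le\varepsilon_{j+2}+\frac4q=\varepsilon_{j+2}+\frac1m\le\frac{2m-j}{2m}.
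\]
This proves~\eqref{eq:eps-bound}. If $i=0$, we conclude that $\varepsilon_0\le1$. If $i=1$, then $\varepsilon_1\le1$, and~\eqref{eq:eps-other} gives $\varepsilon_0\le2+8/q\le3$, since $q\ge8$.
\end{proof}

We have $\varnothing\in S$ and $C[\varnothing]=C$. By Claim~\ref{cl:recursion}, the event $\chi(C)>m$ implies $Y(\varnothing)\ge m$. By Claim~\ref{cl:moment} and Markov's inequality, the latter event has probability at most $4\cdot2^{-m}$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}
\subsection{The grid Ramsey number}
We begin with the key lemma.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Take a random labeling. The choice of $m$ gives $2^{-m}\le1/(4n^3)$, and there are $2\binom n2\le n^2$ conflict graphs. By Lemmas~\ref{lem:separating} and~\ref{lem:chromatic}, the probability that the labeling is not separating, or that some conflict graph has chromatic number greater than $m$, is at most
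\[
 n^32^{-m}+4n^22^{-m}\le\frac14+\frac1n<1.
\]
Hence some labeling has both required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:exclusion} with $s=m$ to the labeling from Lemma~\ref{lem:key}. Since $m\le3\log n+3$, we obtain $g(n)\le qm=4m^2\le36(\log n+1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
Put $n=\lfloor2^{\sqrt r/6-1}\rfloor$. If $n\le1$, the assertion follows from $G(r)\ge2$. Otherwise, $36(\log n+1)^2\le r$, so Theorem~\ref{thm:main} gives an alternating-free coloring of $\Gamma_n$ with at most $r$ colors. Its restriction to any smaller grid is also alternating-free. Therefore $G(r)\ge n+1>2^{\sqrt r/6-1}$.
\end{proof}

\subsection{Applications to generalized Ramsey numbers}
\begin{proof}[Proof of Theorem~\ref{thm:EG}]
The bound $f_3(n,4,3)=O((\log n)^4)$ follows from Lemma~\ref{lem:cfls} and Theorem~\ref{thm:main}, since $f_3(n,4,3)$ is nondecreasing in $n$. We now treat general $k$.

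\medskip\noindent\textbf{The upper bound.}
Let $r=g(n)$, and fix an alternating-free coloring $\varphi:E(\Gamma_n)\to\mathbb Z_r$. For $a<b$ in $[n]$ and $z\in[n]$ with $z<a$ or $z>b$, put
\[
 \theta(a,b;z)=
 \begin{cases}
 \varphi(\{(a,z),(b,z)\}),&\text{if }z>b,\\
 \varphi(\{(z,a),(z,b)\}),&\text{if }z<a.
 \end{cases}
\]
Let $\delta(a,b)$ be the most significant position at which the binary expansions of $a-1$ and $b-1$ differ. It takes at most $\lceil\log n\rceil$ values. If $a<b<c$, then $\delta(a,b)\ne\delta(b,c)$, because $b-1$ has digit $1$ at the first of these positions and digit $0$ at the second.

Color a $k$-set $\{v_1<\cdots<v_k\}$ by the sequence whose $p$-th entry, for $p\in[k-1]$, is
\begin{equation}\label{eq:k-color}
 \Bigl(\delta(v_p,v_{p+1}),\ \sum_{h\in[k]\setminus\{p,p+1\}}\theta(v_p,v_{p+1};v_h)\Bigr),
\end{equation}
where the sum is taken in $\mathbb Z_r$. By Theorem~\ref{thm:main}, the number of colors is at most $(\lceil\log n\rceil\,r)^{k-1}=O_k((\log n)^{3k-3})$.

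Let $Z=\{z_1<\cdots<z_{k+1}\}$ and $E_i=Z\setminus\{z_i\}$. If $j\ge i+2$, then positions $i$ and $i+1$ are occupied by $z_{i+1},z_{i+2}$ in $E_i$ and by $z_i,z_{i+1}$ in $E_j$. Since $\delta(z_{i+1},z_{i+2})\ne\delta(z_i,z_{i+1})$, the sets $E_i$ and $E_j$ have different colors. Thus a color that is repeated on $Z$ appears exactly twice, and on consecutive indices.

Suppose, for a contradiction, that $Z$ receives at most $k-1$ colors. Then there are $i$ and $j\ge i+2$ such that $E_i$ and $E_{i+1}$ have the same color, and $E_j$ and $E_{j+1}$ have the same color. In both $E_j$ and $E_{j+1}$, positions $i$ and $i+1$ are occupied by $z_i,z_{i+1}$. These two sets differ only in that one contains $z_{j+1}$ and the other contains $z_j$. Comparing the sums in~\eqref{eq:k-color} for $p=i$ gives
\[
 \theta(z_i,z_{i+1};z_j)=\theta(z_i,z_{i+1};z_{j+1}).
\]
In both $E_i$ and $E_{i+1}$, positions $j-1$ and $j$ are occupied by $z_j,z_{j+1}$. Comparing the sums for $p=j-1$ gives
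\[
 \theta(z_j,z_{j+1};z_i)=\theta(z_j,z_{j+1};z_{i+1}).
\]
The first equality says that the horizontal edges of the rectangle $\{z_i,z_{i+1}\}\times\{z_j,z_{j+1}\}$ have the same color under $\varphi$. The second says the same of its vertical edges. This contradicts the choice of $\varphi$.

\medskip\noindent\textbf{The lower bound.}
Consider a coloring of the $k$-subsets of $[n]$ in which every $(k+1)$-set receives at least $k$ colors. Put $n'=\lfloor(n-k+3)/2\rfloor$, and choose pairwise disjoint sets $K,A,B\subseteq[n]$ with $|K|=k-3$ and $|A|=|B|=n'$. In the grid on $A\times B$, give the edge $\{(x,y),(x',y)\}$ the color of $K\cup\{x,x',y\}$, and give the edge $\{(x,y),(x,y')\}$ the color of $K\cup\{x,y,y'\}$. If the rectangle $\{x,x'\}\times\{y,y'\}$ were alternating, then $K\cup\{x,x',y,y'\}$ would receive at most $2+(k-3)=k-1$ colors. Hence $f_k(n,k+1,k)\ge g(n')$, and~\eqref{eq:g-lower} completes the proof.
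\end{proof}

Finally, we prove Corollary~\ref{cor:local} by the reduction of Janzer and Janzer~\cite[Section~2]{JJ}.

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Let $\gamma$ be a coloring of the triples of $[n]$ with $f_3(n,4,3)$ colors in which every $4$-set receives at least three colors. For a vertex $v$ and an edge $e$, let $c_v(e)=\gamma(e\cup\{v\})$ if $v\notin e$, and let $c_v(e)$ be one fixed new color if $v\in e$. Consider a path $abcd$. If it is not rainbow under $c_a$, then $\gamma(abc)=\gamma(acd)$. If it is not rainbow under $c_d$, then $\gamma(abd)=\gamma(bcd)$. These equalities cannot both hold, since $\{a,b,c,d\}$ receives at least three colors. Hence $\ell(n,P_3)\le f_3(n,4,3)+1=O((\log n)^4)$ by Theorem~\ref{thm:EG}.
\end{proof}

\section*{Remarks}
\noindent\textbf{The exponent.}~~Theorem~\ref{thm:grid} and~\eqref{eq:shelah} give
\[
 \frac12-o(1)\le\frac{\log\log G(r)}{\log r}\le2+o(1).
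\]
We do not determine the limit of this ratio, nor the exact exponents in Theorem~\ref{thm:EG} and Corollary~\ref{cor:local}. In our coloring, one factor of $\log n$ is the number of tags, which offsets the depth of the tree in~\eqref{eq:eps-two}. The other factor comes from the union bound over the conflict graphs. It would be interesting to know whether $g(n)=(\log n)^{1+o(1)}$.

\end{document}
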